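\documentclass[reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{introthm}{Theorem}
\newtheorem*{introcor}{Corollary}
\newtheorem*{keylem}{Key Lemma}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\oh}{\mathcal O}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\pt}{\mathrm{pt}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Symp}{Symp}

\title[Symplectic monodromy and smooth fillings]{Symplectic monodromy, discrepancies, and smooth fillings of Calabi--Yau threefolds}
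\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A degeneration of K3 surfaces with finite monodromy on cohomology can be filled in with a smooth fibre after base change. This is false for Calabi--Yau threefolds. We prove that it becomes true when the action on cohomology is replaced by the symplectic mapping class: a degeneration of Calabi--Yau threefolds has a smooth projective filling after base change if and only if its symplectic monodromy has finite order for some polarization. In every dimension at least three, we show that finite symplectic monodromy gives a filling with terminal singularities. The proofs attach to each component of a semistable model a Floer cocycle of the monodromy, whose degree is twice the discrepancy of the component.
\end{abstract}
\maketitle

\section*{Introduction}
\subsection*{Background and the main results}

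Let $C$ be a smooth complex algebraic curve and let $0\in C$. A \emph{degeneration} is a smooth projective morphism $\cX^*\to C\setminus\{0\}$ with connected fibres. A \emph{filling} is a flat projective morphism $\cZ\to C$ extending it. The filling-in problem asks whether the monodromy around $0$ decides the existence of a smooth filling after finite base change.

For K3 surfaces the action on cohomology is enough \cite{Kulikov,PP}. The same holds for hyperk\"ahler manifolds, up to birational modification \cite{KLSV}. For surfaces of general type even the smooth isotopy class of the monodromy is not enough \cite{Friedman,Morgan}. The cohomological criterion also fails for Calabi--Yau threefolds \cite{Wang,CvS}, which raises the question of what should replace it. Our answer is the following.
\begin{center}
\emph{For Calabi--Yau threefolds, symplectic monodromy is the only obstruction to a smooth filling.}
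\end{center}

\subsubsection*{Symplectic monodromy}
By a \emph{Calabi--Yau $n$-fold} we mean a smooth connected projective variety $F$ of dimension $n\geq3$ with trivial canonical bundle and $H^1(\oh_F)=H^2(\oh_F)=0$. A \emph{polarization} of a degeneration is a relatively ample line bundle $A$ on $\cX^*$. Choose a K\"ahler form in the class $c_1(A)$ near a small circle around $0$. Parallel transport along the circle defines the \emph{symplectic monodromy}
\[
\phi_A\in\pi_0\Symp(F)
\]
of a fibre $F$. By Moser's argument, its order depends only on $A$.

\begin{introthm}\label{T1}
Let $\cX^*$ be a degeneration of Calabi--Yau threefolds with a polarization $A$. If $\phi_A$ has finite order, then after finite base change there is a smooth filling, on which $A$ extends to a relatively nef line bundle.
\end{introthm}

A polarization which is ample on a smooth filling has trivial monodromy. Theorem~\ref{T1} therefore gives a characterization.

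\begin{introcor}
A degeneration of Calabi--Yau threefolds has a smooth filling after finite base change if and only if $\phi_A$ has finite order for some polarization $A$.
\end{introcor}

In particular, whenever the cohomological criterion fails for such a degeneration, the fibre has a symplectic mapping class of infinite order acting trivially on cohomology.

\subsubsection*{Higher dimensions}
Finite monodromy on cohomology is known to give a filling whose central fibre has canonical singularities \cite{Wang,KLSV}. Symplectic monodromy also detects the crepant divisors.

\begin{introthm}\label{T2}
Let $\cX^*$ be a degeneration of Calabi--Yau $n$-folds, $n\geq3$, with a polarization $A$. If $\phi_A$ has finite order, then after finite base change there is a filling whose central fibre has terminal singularities and trivial canonical bundle.
\end{introthm}

\subsection*{The section-counting cocycles}
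Start with a filling $\cZ$ whose central fibre $Z_0$ has canonical singularities, and let $U\subset Z_0$ be the smooth locus. After base change there is a semistable resolution $\cX\to\cZ$ with
\[
K_\cX=\sum_i a_iX_i .
\]
Here the $X_i$ are the components of the central fibre, $X_0$ is the strict transform of $Z_0$, and $a_0=0$. The other $a_i$ are positive. Each fixed point of a suitable representative of $\phi_A$ belongs to one component $X_i$, which we call its type.

\begin{keylem}[= Lemma~\ref{morse} + Proposition~\ref{cocycles}]
The Floer complex of $\phi_A$ is defined over $\Q[[T]]$, and generators of type $i$ have degree at least $2a_i$. Modulo $T$, the generators of type $0$ form a quotient complex computing $H^\bullet(U)$. Holomorphic planes through $X_i$ define a cocycle $b_i$ of degree $2a_i$ which is nonzero modulo $T$.
\end{keylem}

Suppose that $\phi_A$ is trivial. Its Floer cohomology is then a free module of rank one over the quantum cohomology of $F$, and the Key Lemma forces $b_0$ to be a generator. We use this in two ways.

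\subsubsection*{The case of a crepant divisor}
A crepant divisor over $Z_0$ gives a component with $a_i=1$, and hence a relation $[b_i]=\alpha\cap[b_0]$ with $\alpha$ of degree two. We choose $\cZ$ so that $H^2(F)$ injects into $H^2(U)$. The relation then makes $b_i$ divisible by $T$, which is a contradiction.

\subsubsection*{The case of a terminal point}
In dimension three the remaining singularities are isolated hypersurface singularities. We deform the total space near them to a smooth symplectic manifold and count planes there. No plane passes through a singular point of the central fibre. It follows that the point class annihilates a generator of Floer cohomology, which is again impossible.

\begin{rem}[Foundations]
The fibres have $c_1=0$, so their Floer theory is classical. The resolution $\cX$ may contain spheres of negative Chern number. To define the $b_i$ we therefore use the virtual fundamental chain construction of \cite{FO,FOOO}, which we take as given. It enters only in Proposition~\ref{cocycles}.
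\end{rem}

\begin{rem}[Choice of polarization]
We do not claim that $A$ is ample on the filling in Theorem~\ref{T1}. It is ample when $b_2(F)=1$.
\end{rem}

\subsection*{Relations with other works}
\subsubsection*{Obstructions to smooth fillings}
Earlier obstructions come from Hodge theory \cite{Voisin}, birational geometry \cite{Wang} and motivic zeta functions \cite{LN}. For recent work on the smooth monodromy of surfaces, see \cite{YZ}. Theorem~\ref{T1} goes in the other direction and produces a filling.

\subsubsection*{Floer cohomology of the monodromy}
Seidel used gradings to prove that certain symplectic monodromies have infinite order \cite{Sei00}. The relation between discrepancies and Conley--Zehnder indices is due to McLean \cite{McL16,McL19}. For Milnor fibres, \cite{McL19} and \cite{FP} construct representatives of the monodromy whose fixed points are sorted by the components of a resolution. Section~\ref{dynamics} proves directly the weaker statement that we need. Our fibres are closed, so the differential also has terms of positive energy. The cocycles $b_i$ are what allow us to draw conclusions in the presence of these terms.

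\subsubsection*{Counting sections}
Floer classes defined by counting sections go back to Seidel \cite{Sei97,Sei03}, who also uses the fact that sections avoid critical points. The classes $b_i$ are close in spirit to the logarithmic PSS classes of Ganatra and Pomerleano \cite{GP}.

\subsection*{Structure of the paper}
Section~\ref{models} constructs the algebraic models. Sections~\ref{dynamics}, \ref{complex} and~\ref{planes} describe the fixed points of the monodromy, its Floer complex and the cocycles $b_i$. Theorems~\ref{T1} and~\ref{T2} are proved in Section~\ref{applications}.

\subsubsection*{Conventions}
We shrink $C$ around $0$ freely, and $t$ is a local coordinate at $0$. A base change of ramification index $k$ replaces $\phi_A$ by $\phi_A^k$. Cohomology has rational coefficients unless stated otherwise. We normalize $d^c$ by $d^c\log|z|=d\arg z$. Our terminology for singularities is that of \cite{KM}.

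\section{Minimal models}\label{models}

\begin{df}
A filling $\cZ$ is \emph{canonical} if it is normal, $K_\cZ\sim0$, and its central fibre $Z_0$ is a normal variety with canonical singularities. It is \emph{full} if $H^2(F)$ is spanned by the first Chern classes of line bundles on $\cZ$.
\end{df}

Both properties are preserved by base change.

\begin{prop}\label{goodmodel}
Suppose that $\phi_A$ has finite order. After base change there is a full canonical filling $\cZ$ with the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item A multiple of $A$ extends to a relatively nef line bundle on $\cZ$.
\item There is a relatively ample line bundle $A'$ on $\cZ$ such that $\phi_{A'}$ is trivial.
\end{enumerate}
\end{prop}

\begin{proof}
After base change we may assume that $\phi_A$ is trivial and that there is a semistable filling. Since $H^2(\oh_F)=0$, we may also assume that $H^2(F)$ is spanned by line bundles on $\cX^*$. By \cite{Fujino} there is a $\Q$-factorial filling $\cZ$ such that $K_\cZ\sim0$ and $(\cZ,Z_0)$ is dlt. For such a model, finiteness of the monodromy on $H^n(F)$ implies that $Z_0$ is irreducible with canonical singularities \cite{Wang,KLSV}. In particular $(\cZ,Z_0)$ is plt.

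Let $D$ be the closure of an effective divisor in a multiple of $A$. Run a $(K_\cZ+\epsilon D)$-minimal model program over $C$, with $\epsilon>0$ small \cite{BCHM}. It does not change the generic fibre, where $D$ is ample. It does not contract $Z_0$, which is a whole fibre. Hence it is an isomorphism in codimension one, and it is crepant for $K_\cZ+Z_0\sim0$. The resulting pair is again plt. Its central fibre is therefore normal and klt with trivial canonical bundle, so it is canonical. Rename the resulting model $\cZ$. It is $\Q$-factorial, hence full, and (a) holds.

For (b), take $A'=kA+M$ with $M$ relatively ample and $k$ large and divisible. Trivialize the family over a circle symplectically for $A$, as $(F,\omega_F)\times S^1$. The class $A'/k$ is represented on the fibres by cohomologous forms $\omega_F+\eta_\theta/k$, where $\eta$ represents $M$ and $\theta\in S^1$. For large $k$ their convex hull consists of symplectic forms. Moser's argument then shows that $\phi_{A'}$ is trivial.
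\end{proof}

Let $U\subset Z_0$ be the smooth locus. Compact subsets of $U$ can be pushed into nearby fibres, which gives a restriction map $H^\bullet(F)\to H^\bullet(U)$.

\begin{lem}\label{topU}
For a full canonical filling, $H^1(U)=0$ and $H^2(F)\to H^2(U)$ is injective.
\end{lem}

\begin{proof}
Let $\widetilde Z\to Z_0$ be a log resolution which is an isomorphism over $U$. Canonical singularities are rational, hence Du Bois. Thus $h^1(\oh)$ is constant in the family (see \cite{KLSV}), and $H^1(\widetilde Z)=0$. By the negativity lemma \cite[Lemma 3.39]{KM}, a combination of exceptional divisors which is numerically trivial over $Z_0$ is zero. In particular their classes are independent, and the Gysin sequence gives $H^1(U)=0$.

Let $M$ be a line bundle on $\cZ$ with $c_1(M)|_U=0$. On $\widetilde Z$ its class is a combination of exceptional divisors, so it vanishes by the same lemma. For a relatively ample $A$, we obtain $M\cdot A^{n-1}=M^2\cdot A^{n-2}=0$ on $Z_0$, and hence on $F$. The Hodge index theorem gives $c_1(M)|_F=0$.
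\end{proof}

\subsubsection*{The semistable resolution}
From now on $\cZ$ is a canonical filling with $Z_0$ singular, and $A$ is relatively ample on $\cZ$. Apply resolution of singularities and semistable reduction \cite{KKMS}, blowing up only over $Z_0\setminus U$. After base change we get a projective morphism $\pi\colon\cX\to\cZ$ which is an isomorphism away from $Z_0\setminus U$. Here $\cX$ is smooth and $\{t=0\}=\sum_iX_i$ is a reduced simple normal crossing divisor.

We let $X_0$ be the strict transform of $Z_0$, so that $U=X_0\setminus\bigcup_{j\neq0}X_j$. Over a small disc there is a K\"ahler class
\begin{equation}\label{class}
\pi^*A-\sum_jc_jX_j,\qquad c_0=0,\qquad 0<c_j<\tfrac14\quad(j\neq0).
\end{equation}
Write $K_\cX=\sum a_jX_j$ with $a_0=0$. The $a_j$ are integers. They are the log discrepancies of the pair $(\cZ,Z_0)$, which is plt by inversion of adjunction \cite[Theorem 5.50]{KM}. Together with adjunction, this gives
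\begin{equation}\label{adj}
a_j\geq1\quad(j\neq0),\qquad K_{X_0}=\sum_{j\neq0}(a_j-1)X_j|_{X_0}.
\end{equation}
Thus $Z_0$ is terminal if and only if $a_j\geq2$ for every $X_j\neq X_0$ meeting $X_0$.

\section{Floer cohomology I: fixed points}\label{dynamics}

\subsection{The K\"ahler form}
For each $i$, fix a point $p_i\in X_i$ lying on no other component. Fix also holomorphic coordinates $(w,t)\in\C^n\times\C$ centred at $p_i$.

\begin{lem}\label{form}
For every $\tau>0$ there is a K\"ahler form $\omega$ in the class \eqref{class} such that:
\begin{enumerate}[label=\textup{(\alph*)}]
\item along each $X_i\cap X_j$, unit conormal vectors of $X_i$ and $X_j$ have inner product of modulus at most $\tau$;
\item $\omega$ is Euclidean in the coordinates $(w,t)$ near each $p_i$;
\item off the exceptional divisor, $\omega=\pi^*\omega_\cZ+dd^c\varphi$, where $\omega_\cZ$ is a K\"ahler form on $\cZ$ and $\varphi\to-\infty$ along that divisor.
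\end{enumerate}
\end{lem}

\begin{proof}
Let $s_j$ be the canonical section of $\oh(X_j)$. For suitable Hermitian metrics, a positive multiple of $\sum c_j\log\|s_j\|$ gives a K\"ahler form $\omega_1$ as in (c). We only add $dd^c$ of smooth functions, so (c) will persist.

Put $\omega=\omega_1+\epsilon\sum_jdd^c\log(\|s_j\|^2+\nu^2)$, with $\epsilon$ small and fixed, and let $\nu\to0$. The metric is the sum of a metric uniformly equivalent to $\omega_1$ and of the terms $m_j|Ds_j|^2$. Here $m_j$ is a fixed multiple of $\nu^2/(\|s_j\|^2+\nu^2)^2$.

Near a point of the central fibre, complete the $Ds_j$ of the components through it to a coframe. The matrix of the metric is then $M+\operatorname{diag}(m_j)$, where $M$ is bounded above and below and $m_j=0$ in the added directions. Rescale the $j$th basis vector by $(1+m_j)^{-1/2}$. The new matrix is still bounded above and below. Along $X_i$ we have $m_i\to\infty$, so its $i$th row tends to the $i$th unit vector. The same then holds for its inverse, which proves (a).

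For (b), choose $g$ vanishing to second order at $p_i$ such that $\omega+dd^cg$ is Euclidean. Let $\chi$ be a logarithmic cut-off, equal to $1$ within distance $\epsilon^2$ of $p_i$ and to $0$ beyond distance $\epsilon$. Then $dd^c(\chi g)=\chi\,dd^cg+O(1/|\log\epsilon|)$, so $\omega+dd^c(\chi g)$ is K\"ahler for small $\epsilon$.
\end{proof}

\subsection{Linearization along $X_0$}
Identify a thin neighbourhood of $X_0$ symplectically with a disc bundle in its Hermitian normal bundle $N$. The form there is $\omega|_{X_0}+d(\frac12|v|^2\,d^c\log|v|)$. We take the identification to have identity derivative along $X_0$, and to be the standard one near $p_0$. On $N|_U$ define
\[
\ell(v)=dt(v),\qquad G=|dt|^2\in C^\infty(X_0),\qquad \mu(v)=|v|\,|\partial\log G|.
\]
Locally $G$ is a positive smooth multiple of $\prod_{j\neq0}|s_j|^2$. Fix $G_0>0$ such that $G$ has no critical value in $(0,G_0]$. Then
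\[
B=\{G\geq G_0\}
\]
is a compact deformation retract of $U$. We take $G_0<1$, so that $p_0$ lies in its interior.

Let $\chi$ be a cut-off function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For small $|t|$ put
\[
\tilde t=t\,(\ell/t)^{\chi(\mu)},\qquad Y=\{|\tilde t|=r\},\qquad\theta=\arg\tilde t,
\]
with $\tilde t=t$ outside $\{\mu\leq2\}$. The proof below shows that $\ell/t$ is close to $1$ on $\{\mu\leq2\}$, so this makes sense.

Where $\mu<1$ we have $\tilde t=\ell$. This part of $Y$ is thus an open subset of $U\times S^1$, and
\begin{equation}\label{autonomous}
\omega|_Y=\omega|_U+\tfrac12dd^cH+dH\wedge d\theta,\qquad H=\frac{r^2}{2G}.
\end{equation}

Let $R$ be the vector field spanning $\ker\omega|_Y$ with $d\theta(R)=1$. An \emph{orbit} means a closed trajectory of $R$ of period $2\pi$. A short orbit $y$ bounds a small disc $D_y$ in $\cX$. We say that $y$ has \emph{type $i$} if $D_y\cdot X_j=\delta_{ij}$ for all $j$. For nondegenerate $y$ we write
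\[
\ind D_y=(n-2)+\operatorname{CZ}(y)+2c_1(D_y)
\]
for the expected dimension of the space of holomorphic planes in the class of $D_y$. Both terms are computed in the same trivialization along $y$.

\begin{prop}\label{orbits}
If $\tau$ is small enough, then the following hold for all sufficiently small $r$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The map $\theta\colon Y\to S^1$ is a symplectic fibration with monodromy $\phi_A$.
\item Every orbit has a type, and the lengths of the orbits tend to $0$ with $r$.
\item The orbits of type $0$ lie in $\{\mu<1\}$. They are the constant orbits at the critical points of $G$ in $U$.
\item After a sufficiently small Hamiltonian perturbation, every nondegenerate orbit $y$ of type $i\neq0$ has $\ind D_y\geq0$.
\end{enumerate}
\end{prop}

\begin{proof}
By compactness it suffices to work near a point $p$ of the central fibre. Choose coordinates $z$ at $p$ such that the components through $p$ are $X_j=\{z_j=0\}$ for $j\in I$, and $t=c\prod_{j\in I}z_j$. We may arrange that the metric at $p$ is standard up to $O(\tau)$. Put $\zeta_j=1/z_j$ for $j\in I$, and $\zeta_j=0$ otherwise. We write $\varepsilon$ for any quantity of size $O(\tau)+o(1)$. The constant in $O(\tau)$ depends only on $n$ and $\chi$, and $o(1)$ tends to zero as we approach $p$.

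We first claim that
\begin{equation}\label{dlog}
d\log\tilde t=\sum_j\zeta_j\,dz_j+\varepsilon|\zeta|.
\end{equation}
Only the region $\mu\leq2$ needs attention. Let $v\in N$ lie over the point of $U$ with coordinates $z_j'$, and put $z_0'=dz_0(v)$. Then $\ell=c\prod_{j\in I}z'_j$, and $\mu\leq2$ gives $|v|\leq3|z'_j|$ for $j\in I$. The map $z'\mapsto z$ is the identity on the zero section and is $\varepsilon$-close to the identity in $C^1$. Hence $z_j/z'_j=1+\varepsilon$ for $j\in I$. It follows that $\log(\ell/t)=\varepsilon$ and $d\log(\ell/t)=\varepsilon|\zeta|$. Since $d\chi(\mu)=O(|\zeta|)$, the claim follows.

The same estimate holds for $t(\ell/t)^{s\chi(\mu)}$ with $0\leq s\leq1$. All these functions therefore have symplectic fibres, which proves (a).

From \eqref{dlog} we get $R=\ii\,\bar\zeta/|\zeta|^2+\varepsilon/|\zeta|$. Thus $|R|=O(r^{1/(n+1)})$, and along a trajectory
\[
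\frac{d}{d\theta}\log z_j=\ii\,\lambda_j+\varepsilon,\qquad\lambda_j=\frac{|\zeta_j|^2}{|\zeta|^2},\qquad j\in I.
\]
In time $2\pi$ each $\log|z_j|$ changes by $\varepsilon$, and hence so does each $\lambda_j$. On an orbit, $\lambda_j$ is therefore within $\varepsilon$ of the winding number of $z_j$. The $\lambda_j$ are nonnegative and sum to $1$. So one winding number equals $1$ and the others vanish, which proves (b).

On $\{\mu\leq2\}$ we have $\mu^2=(1-\lambda_0)/\lambda_0+\varepsilon$. Hence orbits of type $i\neq0$ avoid this region. Likewise orbits of type $0$, on which $|z_0|$ is much smaller than the other $|z_j|$ with $j\in I$, lie in $\{\mu<1\}$.

For (c) we use \eqref{autonomous}. The flow is that of the autonomous Hamiltonian $H$ for a K\"ahler form uniformly equivalent to $\omega|_U$. On a fixed compact subset of $U$, the function $H$ is $C^2$-small, so all orbits there are constant. Near a point of $X_0\setminus U$ we have
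\[
d^c\log G=2\,d\arg\prod_{j\in I\setminus\{0\}}z'_j+O(1),\qquad|d\log G|\to\infty.
\]
The argument of this product is therefore strictly monotone along the flow. An orbit of type $0$ has winding number zero around each of these divisors, so there is no such orbit there.

For (d), use the coordinates other than $z_i$ on the fibres near an orbit of type $i$. The field $R$ is a smooth function of $(z,\zeta)$, homogeneous of degree $-1$ in $\zeta$. Along a fibre,
\[
d\zeta_j=-\zeta_j^2\,dz_j\quad(j\neq i),\qquad d\zeta_i=\zeta_i\sum_{j\neq i}\zeta_j\,dz_j .
\]
Also $|\zeta_j|^2=\varepsilon|\zeta|^2$ for $j\neq i$. Hence the derivative of $R$ along the fibres is small, and the coordinate frame is nearly unitary. The linearized flow stays close to the identity in this frame. After a small perturbation we thus have $|\operatorname{CZ}(y)|\leq n$. In the same frame $c_1(D_y)=1$, because $R$ is close to $\ii\,z_i\partial_{z_i}$. Therefore $\ind D_y=n+\operatorname{CZ}(y)\geq0$.
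\end{proof}

\section{Floer cohomology II: the complex}\label{complex}

\subsection{Floer data}
We fix $\tau$ and $\omega$. Choose $\varrho>0$ so that the balls $\{|w|\leq\varrho\}$ lie in the Euclidean charts, and the one at $p_0$ lies in the interior of $B$. We call the regions $\{|w|\leq\varrho\}$ the \emph{tubes}. We then choose $r$ small, and finally $\delta>0$ much smaller.

We perturb $\omega|_Y$ to $\omega_h=\omega|_Y+dh\wedge d\theta$ in two steps. First, replace $H$ in \eqref{autonomous} by $r^2\beta(1/G)$. Here $\beta$ is smooth, is constant on $[0,1/G_0]$, has positive derivative afterwards, and equals $x/2$ for $x\geq2/G_0$. The orbits of type $0$ become the constant orbits at the points of $B$. The other orbits are unchanged.

Second, add a function of size $O(\delta)$ with the following properties.
\begin{itemize}
\item On each tube it equals $\frac\delta2|w|^2$.
\item Near $B\times S^1$ it equals $\delta f$. Here $f$ is a Morse function, is an increasing function of $1/G$ near $\partial B$, and attains its maximum over $B$ along $\partial B$.
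\item All resulting orbits are nondegenerate.
\end{itemize}
From now on, orbits are those of $\omega_h$. We write $x_i$ for the orbit $w=0$ in the $i$th tube.

\subsubsection*{The completion}
The Hamiltonian flow of $\theta$ gives a collar of $Y$ on which $\omega=\omega|_Y+d(\rho\,d\theta)$. We extend $\omega$ to
\[
W=\{|\tilde t|\leq r\}\cup([0,\infty)\times Y)
\]
by the formula
\[
\Omega=\omega|_Y+d\big((\rho(s)+\kappa(s)h)\,d\theta\big).
\]
Here $\kappa$ increases from $0$ to $1$ on a compact interval, and $\rho$ is increasing and of size $O(r^2)$, with $\rho'>|\kappa'h|$. Then $\Omega$ is symplectic.

Extend each $D_y$ to a plane in $W$ asymptotic to $y$, and let $\cA(y)$ be its $\Omega$-area. For small $r$ we have
\begin{equation}\label{small}
|\cA(y)|<\tfrac12\min\big(\pi\varrho^2,\ \min_{j\neq0}c_j\big).
\end{equation}
For orbits of type $0$, the area $\cA$ is $2\pi\delta f$ up to an additive constant.

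\subsubsection*{The Floer complex}
For an orbit of type $i$, set
\begin{equation}\label{degree}
\deg y=\ind D_y+2a_i.
\end{equation}
Since $c_1(\cX)=-\sum a_jX_j$, a cylinder in $\R\times Y$ with negative end $y$ and positive end $y'$ has index $\deg y'-\deg y$. For type $0$, the degree is the Morse index of $f$.

Let $\Lambda$ be the universal Novikov field over $\Q$, with its variable $T$ in degree zero. Let $CF^\bullet$ be the graded $\Lambda$-vector space spanned by the orbits. Choose a generic cylindrical almost complex structure $J$ which is standard on the fibres of the tubes. The differential $d$ counts Floer cylinders $u$ of index one, with weight $T^{E(u)}$, where $E(u)=\int u^*\omega_h$. The cap product $\alpha\cap$ with $\alpha\in H^\bullet(F)$ counts cylinders passing through a cycle dual to $\alpha$ in a fixed fibre. We use the following classical result, which applies because $c_1(F)=0$.

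\begin{thm}[\cite{HS,PSS}, see also {\cite[Chapter 12]{MS}}]\label{PSS}
If the monodromy of $(Y,\omega_h)$ is a Hamiltonian diffeomorphism, then the cohomology $HF^\bullet$ of $CF^\bullet$ is a free module of rank one over the quantum cohomology $H^\bullet(F;\Lambda)$, with a homogeneous generator.
\end{thm}

Since $H^1(F)=0$, the hypothesis holds whenever $\phi_A$ is trivial.

\subsection{Reduction modulo $T$}
For $y$ of type $i$, put $\hat y=T^{\cA(y)+c_i}y$. Let $\mathsf C^\bullet\subset CF^\bullet$ be the $\Q[[T]]$-span of the $\hat y$.

\begin{lem}\label{morse}
The data can be chosen so that the following hold.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Orbits of type $i$ have degree at least $2a_i$. In particular $\mathsf C^{<0}=0$, and all orbits of degree at most one have type $0$.
\item The differential and the cap products preserve $\mathsf C^\bullet$.
\item In $\mathsf C^\bullet/T\mathsf C^\bullet$, the orbits of nonzero type span a subcomplex preserved by the cap products. The quotient $\mathsf M^\bullet$ is the Morse complex of $f$. It computes $H^\bullet(U)$, and $\alpha\cap$ induces the cup product with $\alpha|_U$.
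\end{enumerate}
\end{lem}

\begin{proof}
Part (a) follows from Proposition~\ref{orbits} and \eqref{adj}.

Let $u$ be a Floer cylinder from $y$ of type $i$ to $y'$ of type $j$. The closed class $\bar u=D_y+u-D_{y'}$ satisfies $X_k\cdot\bar u=\delta_{ik}-\delta_{jk}$. By \eqref{class},
\[
0\leq E(u)=A\cdot\bar u+(\cA(y')+c_j)-(\cA(y)+c_i).
\]
So $u$ has weight $T^{A\cdot\bar u}$ in the basis $\hat y$. The exponent is an integer, and it is greater than $-1$ by \eqref{small}. This proves (b). If $A\cdot\bar u=0$ and $j=0$, the same inequality forces $i=0$. This gives the subcomplex in (c).

It remains to identify the cylinders with $i=j=0$ and $A\cdot\bar u=0$. They have energy $O(\delta)$. First take $J$ independent of $\theta$ near $B\times S^1$, with $f$ Morse--Smale. As $\delta\to0$, the mean value inequality gives $\partial_su\to0$ uniformly. Every loop $u(s,\cdot)$ is then close to an orbit for $\delta=0$. The constant orbits in $B$ are isolated from the other such orbits, so $u$ stays in an arbitrarily small neighbourhood of $B\times S^1$.

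There the Hamiltonian is autonomous and arbitrarily $C^2$-small, up to a constant. By the argument of \cite[Section 7]{SZ}, these cylinders are exactly the gradient lines of $f$, and they are regular. Their counts survive a small generic perturbation of $J$ outside the tubes. Such a perturbation suffices for transversality, since every nontrivial cylinder leaves the tubes. Finally, $f$ increases towards $\partial B$ and the differential increases $f$. The Morse complex therefore computes $H^\bullet(B)=H^\bullet(U)$, with its usual module structure.
\end{proof}

\begin{lem}\label{generator}
Suppose that $\phi_A$ is trivial and that $b\in CF^0$ is a nonzero cocycle. Then $\alpha\mapsto\alpha\cap[b]$ is a graded isomorphism $H^\bullet(F;\Lambda)\to HF^\bullet$.
\end{lem}

\begin{proof}
Since $CF^{<0}=0$, the class $[b]$ is nonzero, and the generator in Theorem~\ref{PSS} has nonnegative degree. As $HF^0\neq0$, this degree is zero. Hence $[b]$ is a nonzero multiple of the generator.
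\end{proof}

\section{Floer cohomology III: section-counting cocycles}\label{planes}

A plane in $W$ asymptotic to an orbit has \emph{type $i$} if its intersection number with $X_j$ is $\delta_{ij}$ for all $j$. By \eqref{degree}, a plane of type $i$ asymptotic to $y$ has index $\deg y-2a_i$.

\begin{prop}\label{cocycles}
For every $i$ there is a cocycle $b_i\in\mathsf C^{2a_i}$ whose coefficient at $\hat x_i$ is $\pm1$ modulo $T$. If $i\neq0$, then $b_i$ maps to zero in $\mathsf M^\bullet$.
\end{prop}

Before the proof we determine the curves of small area asymptotic to $x_i$.

\subsection{The constant planes}
The completed $i$th tube is $\{|w|\leq\varrho\}\times\C$, with coordinate $z=e^{s+\ii\,\theta}$ on $\C$. Extend $\kappa$ by zero, and put
\[
\xi=w\exp\Big(-\delta\int_{-\infty}^s\kappa\Big).
\]
We give the tube the complex structure for which $(\xi,z)$ are holomorphic. It is cylindrical for large $s$. A direct computation gives
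\[
\Omega=\tfrac14dd^c|w|^2+\sigma,
\]
where $\sigma$ is an area form on $\C$ of total area $\cA(x_i)$. The function $\log|w|$ is plurisubharmonic, because $\kappa$ is nondecreasing. Extend these structures and the cylindrical $J$ to a tame almost complex structure on $W$.

The plane $\{w=0\}$ is holomorphic and has type $i$. Its normal deformation operator is $\bar\partial$ on $\oh_{\PP^1}(-1)^{\oplus n}$. It is thus regular of index zero, and $\deg x_i=2a_i$.

A \emph{broken plane} consists of a plane in $W$ followed by finitely many Floer cylinders, possibly with trees of spheres attached. Its area is the sum of the $\Omega$-areas and the $\omega_h$-areas of its components. By \cite{BEHWZ}, applied to the stable Hamiltonian structure $(\omega_h,d\theta)$, the stable broken planes of bounded area asymptotic to a given orbit form a compact space. No other buildings occur. Indeed $d\theta$ is closed and all closed trajectories wind positively, so each level has exactly one noncompact component, and its ends have period $2\pi$.

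\begin{lem}\label{constant}
The only stable broken plane asymptotic to $x_i$ with area less than $\frac12\pi\varrho^2$ is $\{w=0\}$.
\end{lem}

\begin{proof}
Consider the component $u$ with positive end $x_i$, and suppose that $w\circ u$ does not vanish identically near the puncture. There $|w|$ is a constant multiple of $|\xi||z|^\delta$, and it tends to zero. So $\xi\circ u$ extends holomorphically and vanishes at the puncture. The subharmonic function $\log|w\circ u|$ therefore has Lelong number at least $1-\delta$ there.

Let $S$ be the component of $u^{-1}\{|w|\leq\varrho\}$ containing the puncture. Decreasing $\varrho$ slightly, we may assume that it is a regular value. Stokes' theorem gives
\[
\int_S\tfrac14dd^c|w|^2=\frac{\varrho^2}2\int_{\partial S}d^c\log|w|\geq\pi\varrho^2(1-\delta).
\]
This exceeds the area bound. Hence $u$ lies in $\{w=0\}$. The same estimate excludes a nonconstant sphere meeting $\{w=0\}$. Descending through the levels proves the lemma.
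\end{proof}

\subsection{The cocycles}
\begin{proof}[Proof of Proposition~\ref{cocycles}]
Let $\overline{\mathcal M}_i(y,E)$ be the compact space of stable broken planes asymptotic to $y$, of area $E$, whose total class has type $i$. Its virtual dimension is $\deg y-2a_i$. Its only degenerations are sphere bubbling and Floer breaking at nondegenerate simple orbits. These are the degenerations that occur in Hamiltonian Floer theory, and the local analysis at each of them is the same.

We apply the virtual fundamental chain construction of \cite{FO,FOOO} to these spaces. In virtual dimension zero it gives numbers $n_i(y,E)\in\Q$, and we use two of their properties. First, they agree with the signed count when the space is empty or consists of regular points. Second, the boundary in virtual dimension one consists of a rigid plane followed by a Floer cylinder of index one. The second property says that
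\[
b_i=T^{c_i}\sum_{\deg y=2a_i}\ \sum_En_i(y,E)\,T^E\,y
\]
is a cocycle.

Let $u$ be a broken plane of type $i$ asymptotic to $y$ of type $j$, and put $\bar u=u-D_y$. Its area is
\[
0<E=A\cdot\bar u-c_i+c_j+\cA(y).
\]
It thus contributes a multiple of $T^{A\cdot\bar u}\hat y$ to $b_i$. By \eqref{small} the integer $A\cdot\bar u$ is nonnegative, so $b_i\in\mathsf C^{2a_i}$. It is positive if $i\neq0$ and $j=0$, which gives the last assertion.

Finally, if $y=x_i$ and $A\cdot\bar u=0$, then $E=\cA(x_i)$. By Lemma~\ref{constant} and \eqref{small}, this moduli space is a single regular point.
\end{proof}

\section{Applications to fillings}\label{applications}

\subsection{Crepant divisors}
\begin{thm}\label{terminal}
Let $\cZ$ be a full canonical filling of a degeneration of Calabi--Yau $n$-folds, and let $A$ be relatively ample on $\cZ$. If $\phi_A$ has finite order, then $Z_0$ has terminal singularities.
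\end{thm}

\begin{proof}
Suppose not. Base change does not alter $Z_0$, so we may assume that $\phi_A$ is trivial and that the constructions above apply. By \eqref{adj} there is a component $X_i$ with $a_i=1$.

By Proposition~\ref{cocycles} and Lemma~\ref{generator}, the class $[b_i]\in HF^2$ lies in $H^2(F;\Lambda)\cap[b_0]$. This is a linear condition with coefficients in $\Q(\!(T)\!)$, so it can be solved over that field. Clearing denominators, we get
\begin{equation}\label{relation}
T^kb_i=\alpha\cap b_0+dz,\qquad\alpha\in H^2(F)[[T]],\qquad z\in\mathsf C^1.
\end{equation}
Choose such a relation with $k\geq0$ minimal.

Project \eqref{relation} to $\mathsf M^\bullet$. The left-hand side maps to zero. The cocycle $b_0$ maps to $\pm1\in H^0(U)$, since $U$ is connected. Hence the constant term of $\alpha$ restricts to zero in $H^2(U)$. By Lemma~\ref{topU}, $\alpha$ is divisible by $T$.

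The image of $z$ in $\mathsf M^1$ is now closed. It is exact because $H^1(U)=0$. By Lemma~\ref{morse}(a), the complexes $\mathsf C^\bullet/T\mathsf C^\bullet$ and $\mathsf M^\bullet$ agree in degrees $0$ and $1$. After subtracting a coboundary from $z$, we may therefore assume that $z$ is divisible by $T$ as well.

If $k>0$, dividing \eqref{relation} by $T$ contradicts minimality. If $k=0$, then $b_i$ is divisible by $T$, contradicting Proposition~\ref{cocycles}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Apply Theorem~\ref{terminal} to the filling $\cZ$ and the line bundle $A'$ of Proposition~\ref{goodmodel}.
\end{proof}

\subsection{Terminal points}
\begin{thm}\label{smooth}
Let $\cZ$ be a canonical filling of a degeneration of Calabi--Yau threefolds, and let $A$ be relatively ample on $\cZ$. If $Z_0$ is terminal and $\phi_A$ has finite order, then $Z_0$ is smooth.
\end{thm}

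Suppose that $Z_0$ is singular. As before we may assume that $\phi_A$ is trivial. By Lemma~\ref{generator}, a nonzero cocycle $b\in CF^0$ satisfies $[\pt]\cap[b]\neq0$. Theorem~\ref{smooth} thus follows from the next proposition.

\begin{prop}\label{point}
If $n=3$ and $Z_0$ is terminal and singular, then there is a nonzero cocycle $b\in CF^0$ with $[\pt]\cap[b]=0$.
\end{prop}

We construct $b$ from a second symplectic manifold with the same end as $W$.

\begin{lem}\label{smoothing}
Under these assumptions there is a symplectic $8$-manifold $W'$, with the same cylindrical end and the same $0$th tube as $W$, and a tame almost complex structure on it, such that:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $c_1(W')=0$, and every plane asymptotic to $y$ has index $\deg y$;
\item $W'$ contains $Z_0$ as an almost complex divisor, and its intersection number is $1$ with every plane and $0$ with every sphere;
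\item near each singular point $p$ of $Z_0$ the structure is integrable, and $Z_0=\{t=0\}$ for a holomorphic function $t$ with $dt(p)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
Terminal Gorenstein threefold singularities are isolated hypersurface singularities \cite[Corollary 5.38]{KM}. Near each of them, $\cZ$ is thus a hypersurface $\{P(x,t)=0\}$ in $\C^4\times\C$.

By Lemma~\ref{form}(c), we have $\omega=dd^c\psi$ on a punctured neighbourhood of $p$ in $\cZ$, with $\psi\to-\infty$ at $p$. Replace $\psi$ by a regularized maximum of $\psi$ and $|x|^2+|t|^2-L$. For large $L$ this changes $\omega$ only in a tiny neighbourhood of $p$, disjoint from $Y$. Close to $p$ the new form is the restriction of a Euclidean form.

In that Euclidean region, replace $P$ by $P+\eta\chi_pt$. Here $\chi_p$ is a cut-off function equal to $1$ near $p$, and $\eta\in\C$ is small and generic. Where $\chi_p=1$ the result is a smooth complex hypersurface. This follows from Sard's theorem off $\{t=0\}$, from the smoothness of $Z_0$ at its other points, and from $\partial_tP+\eta\neq0$ at $p$. Its tangent space at $p$ is $\{dt=0\}$. Where $\chi_p$ varies, the result is $C^1$-close to the smooth part of $\cZ$, and so it is symplectic.

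Attaching the end of $W$ gives $W'$. The zero set of $t$ is still $Z_0$, and we can choose a tame almost complex structure preserving it. This gives (c). It also gives (b), since $t$ winds once along each orbit.

The holomorphic volume form of $\cZ$ is locally a Poincar\'e residue. It therefore deforms to a nowhere vanishing section of the canonical bundle of $W'$, unchanged near $Y$. On $\cX$ the same form has divisor $\sum a_jX_j$. Comparing with \eqref{degree} gives (a).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{point}]
Perturb the almost complex structure on $W'$ slightly and generically on a compact set, keeping (b) and (c). Planes are somewhere injective and not contained in $Z_0$, so they are regular. Simple spheres not contained in $Z_0$ have Chern number zero, and they sweep out a set of real codimension at least $4$.

Consider a simple sphere in $Z_0$. It leaves the Stein neighbourhoods of the singular points, so its lift to the resolution $X_0$ is regular there. If it passed through a singular point, then by \eqref{adj} and terminality its lift would have negative Chern number. In real dimension six this means negative index. Hence spheres in $Z_0$ avoid the singular points, and they are isolated. By (b) and positivity of intersections, any sphere meeting $Z_0$ lies in $Z_0$. So no sphere in $W'$ passes through a singular point of $Z_0$.

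All spheres have Chern number zero and sweep out codimension at least $4$. Consequently no bubbling occurs in the moduli spaces of dimension at most one used below (see \cite{HS,MS}).

Let $b\in CF^0$ be the count of rigid planes in $W'$, weighted by area. It is a cocycle. Lemma~\ref{constant} holds in $W'$ before the perturbation, and its single regular solution persists afterwards. So the coefficient of $x_0$ in $b$ is nonzero.

Fix a singular point $p$ of $Z_0$. Choose a generic path $\gamma\colon[0,\infty)\to W'$ which starts at $p$ and eventually runs along a ray of the cylindrical end. Consider planes asymptotic to $y$ with a marked point mapped to $\gamma$. They form a manifold of dimension $\deg y-5$. Let $z\in CF^5$ be the weighted count in dimension zero. For $\deg y=6$ the ends and boundary points are of three kinds.
\begin{enumerate}
\item A Floer cylinder of index one breaks off. These ends contribute $dz$.
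\item The marked point goes to infinity. These ends consist of a rigid plane and a cylinder through a point, and they contribute $[\pt]\cap b$.
\item The marked point is mapped to $p$.
\end{enumerate}
The third case does not occur. Since $dt(p)=0$, a plane through $p$ has local intersection number at least $2$ with $Z_0$. Its other intersections are positive, and this contradicts Lemma~\ref{smoothing}(b). Therefore $[\pt]\cap b=\pm dz$.
\end{proof}

\subsection{Smooth fillings}
\begin{proof}[Proof of Theorem~\ref{T1}]
Take $\cZ$ and $A'$ as in Proposition~\ref{goodmodel}. The central fibre is terminal by Theorem~\ref{terminal}, and hence smooth by Theorem~\ref{smooth}. Thus $\cZ\to C$ is smooth. The line bundle $A$ extends over $\cZ$, and the extension is relatively nef by Proposition~\ref{goodmodel}(a).
\end{proof}

\begin{exmp}
Let a family of smooth quintic threefolds in $\PP^4$ degenerate to a singular quintic with canonical singularities, not necessarily isolated. The family is a canonical filling, and it is full because $b_2(F)=1$. By Theorems~\ref{terminal} and~\ref{smooth}, its symplectic monodromy has infinite order.
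\end{exmp}

\end{document}
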